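\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tL}{\tilde{\Lambda}}
\newcommand{\twp}{\tilde{\wp}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\begin{document}

\title[The Inozemtsev spin chain]
{The Inozemtsev spin chain and the elliptic Calogero-Moser system: completeness of the Bethe Ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bethe Ansatz for Inozemtsev's elliptic spin chain is complete for every length, every number of magnons and every period, when multiple solutions are counted together with their derivatives. For the Hermitian chain, derivatives are needed only if two Bethe roots coincide.
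\end{abstract}

\maketitle

\section{Introduction}

In 1990 Inozemtsev introduced a periodic chain of $N$ spins $1/2$ in which any two spins are coupled through the Weierstrass $\wp$-function of their distance \cite{I90}. As one period varies, this chain interpolates between the Heisenberg chain and the Haldane-Shastry chain. A family of commuting Hamiltonians for it was constructed by Chalykh \cite{Ch}.

A Bethe Ansatz for the states with $M$ reversed spins (magnons) was found in \cite{I95}. One takes a Bloch eigenfunction of the $M$-particle elliptic Calogero-Moser system, multiplies it by a plane wave, symmetrizes, and restricts to integer points. The result satisfies the eigenvalue equation of the chain if the Bloch multipliers obey certain transcendental equations. These were written out in \cite{I00} with the help of a formula of Felder and Varchenko \cite{FV}, and the construction was reworked by Klabbers and Lamers \cite{KL}.

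The construction does not show that the equations have enough solutions, or that the resulting vectors are non-zero and independent. This is the problem of completeness. Inozemtsev solved it for $M=2$ \cite{I93}, and that case is treated in detail in \cite{KL}. As far as we know, the problem has remained open for $M\geq 3$. For the Heisenberg chain the corresponding problem was solved by Mukhin, Tarasov and Varchenko \cite{MTV}.

In this paper we prove completeness for all $N$, all $M$ and all periods. Every solution with distinct roots gives a non-zero highest weight eigenvector, and every eigenvalue comes from a solution. The Bethe vectors, together with the derivatives attached to multiple solutions, span the whole space of highest weight vectors (Theorem \ref{thm:complete}). For the Hermitian chain we show further that derivatives can be needed only at a repeated root (Theorem \ref{thm:herm}). Repeated roots have to be allowed, since already for $M=2$ roots collide at special periods \cite{KL}.

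Our method comes from Takemura's Bethe Ansatz for the Heun equation \cite{Tak}, which extends Hermite's treatment of the Lam\'e equation \cite{WW}. There the product of two Bloch solutions with inverse multipliers is doubly periodic, so it can be found by linear algebra. The Bethe Ansatz equation is then solved by holomorphic continuation from a limit in which it becomes algebraic.

We observe that Inozemtsev's equations also say that a certain product is doubly periodic. The factors are a Calogero-Moser eigenfunction and $M$ solutions of the Lam\'e equation. Such products lie in a linear space defined by periodicity and local expansions alone, and we identify this space with the space of highest weight vectors. To see that it is large enough, we attach a momentum to each site, as in Krichever's work on elliptic solitons \cite{Kr}. For large momenta the equations tend to those of the Gaudin model, where completeness is known \cite{RV,SV}. The linear problem depends polynomially on the momenta, so we can return to momentum zero.

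The chain and its Bethe vectors are recalled in section \ref{sec:H}. In section \ref{sec:ker} we introduce the linear space and embed it into the space of spins. The Gaudin limit is studied in section \ref{sec:lim}, and completeness is deduced in section \ref{sec:eig}. Section \ref{sec:com} contains comments, and the formulae for elliptic functions that we use are listed in the appendix.

\section{The Hamiltonian of the Inozemtsev chain and the Bethe vectors}\label{sec:H}

Fix integers $N$ and $M$ with $1\leq M\leq N/2$, and a number $\tau$ in the upper half plane. Set $\Lambda=N\Z+\tau\Z$ and $\tL=\Z+\tau\Z$. The Weierstrass functions and quasi-periods of $\Lambda$ are written $\wp,\zeta,\sigma,\eta$, and those of $\tL$ carry a tilde. The standard basis of $\C^M$ is $\e_1,\dots,\e_M$. For a permutation $w\in\mathfrak S_M$ we put $x_w=(x_{w(1)},\dots,x_{w(M)})$.

The Hamiltonian of the chain acts on $(\C^2)^{\otimes N}$ by
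\[
H=\sum_{1\leq i<j\leq N}\wp(i-j)(1-P_{ij}),
\]
where $P_{ij}$ exchanges two factors. It is Hermitian if $\tau$ is purely imaginary. We regard a vector with $M$ reversed spins as a symmetric function $\Psi(n)$ on $\{1,\dots,N\}^M$ which vanishes when two arguments coincide. For $n$ with distinct entries,
\begin{equation}\label{Hn}
(H\Psi)(n)=\sum_{m=1}^M\ \sum_{j\notin\{n_1,\dots,n_M\}}\wp(n_m-j)\bigl(\Psi(n)-\Psi(n)|_{n_m=j}\bigr).
\end{equation}
Since $H$ commutes with the total spin operators $S^{\pm}$, it is enough to study it on the spaces of highest weight vectors
\[
\cS=\Bigl\{\Psi\Bigm|\sum_{j=1}^N\Psi(j,n_2,\dots,n_M)=0\Bigr\},\qquad \dim\cS=\binom NM-\binom N{M-1}.
\]

The integrals $D_1,\dots,D_M$ of the elliptic Calogero-Moser system are defined by
\[
X^M+\sum_{r=1}^MD_rX^{M-r}=\sum_{J}\ \prod_{\{i,j\}\in J}2\wp(x_i-x_j)\prod_{k\notin\bigcup J}(X+\partial_{x_k}),
\]
where $J$ runs over all sets of disjoint pairs in $\{1,\dots,M\}$. The principal symbol of $D_r$ is the elementary symmetric polynomial $e_r$. The Hamiltonian is
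\[
H_{CM}=D_2-\tfrac12D_1^2=-\tfrac12\sum_m\partial_{x_m}^2+2\sum_{i<j}\wp(x_i-x_j).
\]
We quote the following facts.

\begin{prop}[\cite{OS}, {\cite[\S 3]{CEO}}]\label{prop:CEO}
The operators $D_r$ commute. For $\lambda\in\C^M$, the system $D_r\psi=\lambda_r\psi$ $(r=1,\dots,M)$ is equivalent, off the hyperplanes $x_i-x_j\in\Lambda$, to a flat connection of rank $M!$ depending polynomially on $\lambda$. For every $\lambda$, all solutions are meromorphic on $\C^M$.
\end{prop}

Let $\cE_\lambda$ be the space of solutions. The translations by $\Lambda^M$ act on it and commute. Hence it contains a Bloch function, that is, a joint eigenvector of these translations.

Next we recall Hermite's solution of the Lam\'e equation for the lattice $\tL$. For $q\notin\tL$ and $\gamma\in\tL$, set
\[
\Phi(y,q)=\frac{\tilde\sigma(y+q)}{\tilde\sigma(y)\tilde\sigma(q)}e^{-\tilde\zeta(q)y},\qquad \mu(\gamma,q)=\exp\bigl(\tilde\eta(\gamma)q-\gamma\tilde\zeta(q)\bigr).
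\]
Both are $\tL$-periodic in $q$, and $\Phi(y+\gamma,q)=\mu(\gamma,q)\Phi(y,q)$. Put $C_0=\sum_{j=1}^{N-1}\wp(j)$ and
\[
L_2=-\tfrac12\partial_y^2+\twp(y)+C_0,\qquad L_3=\partial_y^3-3\twp(y)\partial_y-\tfrac32\twp'(y).
\]
Then
\begin{equation}\label{Lame}
L_2\Phi=\bigl(C_0-\tfrac12\twp(q)\bigr)\Phi,\qquad L_3\Phi=\tfrac12\twp'(q)\Phi .
\end{equation}

We call a Laurent series in $t$ \emph{admissible} if it has at most a simple pole and no constant term. Expansions in $t=x_i-x_j-\gamma$ are always taken with $x_i+x_j$ and the remaining variables fixed. Let $\cQ$ be the space of functions $\psi(x)$ such that $\psi\prod_{i<j}\sigma(x_i-x_j)$ is entire and $\psi$ is admissible at each hyperplane $x_i-x_j=\gamma\in\Lambda$.

\begin{lemma}\label{lem:adm}
The operators $D_r$ preserve admissibility at $x_i-x_j\in\Lambda$, and $L_2,L_3$ preserve admissibility at $y\in\tL$. Moreover $\cE_\lambda\subset\cQ$.
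\end{lemma}
\begin{proof}
Admissibility is preserved by $\partial_t^2-2t^{-2}$, by $t\partial_t$, and by operators in the other variables whose coefficients are regular and even in $t$. This settles $L_2$. In the generating function of the $D_r$, the terms where $i$ and $j$ are paired with each other or are both unpaired combine into operators of these kinds. The sum of the remaining terms is regular, invariant under $t\to-t$, and of order at most one in $\partial_t$. So it is also built from these operators.

Since $\twp=t^{-2}+ct^2+O(t^4)$, the operator $L_3$ sends $t^2$ to $-3t^{-1}+O(t)$, and it sends $t^{-1},t,t^3,t^4,\dots$ to $O(t)$.

Finally $H_{CM}=-\partial_t^2+2t^{-2}+\cdots$, where the omitted terms are regular and free of $\partial_t$. Hence the leading exponent of $\psi\in\cE_\lambda$ is $-1$ or $2$. The coefficient of $t^{-2}$ in the eigenvalue equation shows that the constant term vanishes.
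\end{proof}

We can now state Inozemtsev's Ansatz. Let $q=(q_1,\dots,q_M)$ consist of non-zero points of $\C/\tL$, called the roots. Let $\psi\in\cQ$ be non-zero. We say that $(q,\psi)$ solves the \emph{Bethe Ansatz equation} if $H_{CM}\psi=E_{CM}\psi$ for some constant $E_{CM}$ and
\begin{equation}\label{BAE}
\psi(x+\gamma\e_m)=\mu(\gamma,q_m)^{-1}\psi(x)\qquad(\gamma=N,\tau;\ m=1,\dots,M).
\end{equation}
The \emph{Bethe vector} (at points with distinct entries) and its energy are
\begin{align}
\Psi(n)&=\sum_{w\in\mathfrak S_M}\psi(n_w)\prod_{m=1}^M\mu(1,q_m)^{n_{w(m)}},\label{BV}\\
E&=MC_0-\frac12\sum_{m=1}^M\twp(q_m)-E_{CM}.\label{BE}
\end{align}

Equation (\ref{BAE}) says that $\psi(x)\prod_m\Phi(y_m,q_m)$ is invariant under the translations
\begin{equation}\label{transl}
(x,y)\mapsto(x+\gamma\e_m,\,y+\gamma\e_m)\qquad(\gamma\in\Lambda;\ m=1,\dots,M).
\end{equation}
This form shows how to count multiple solutions. Let $W_q$ be the space of finite sums
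\begin{equation}\label{Wq}
G(x,y)=\sum_{\nu\in\Z_{\geq0}^M}\psi_\nu(x)\,\partial_q^\nu\prod_{m=1}^M\Phi(y_m,q_m),\qquad\psi_\nu\in\cQ,
\end{equation}
which are invariant under (\ref{transl}). To $G$ we attach the \emph{generalized Bethe vector}
\begin{equation}\label{GBV}
\Psi(n)=\sum_{w\in\mathfrak S_M}\sum_\nu\psi_\nu(n_w)\,\partial_q^\nu\prod_{m=1}^M\mu(1,q_m)^{n_{w(m)}} .
\end{equation}
These vectors form a space $B_q$, which does not depend on the order of the roots.

\section{The space of doubly periodic kernels}\label{sec:ker}
\subsection{Kernels and the action of the Hamiltonian}

Let $p\in\C^N$ and $b\in\C$. Set
\[
\Theta(x,y)=\prod_{1\leq i<j\leq M}\sigma(x_i-x_j)\prod_{m=1}^M\prod_{j=1}^N\sigma(y_m-j).
\]
A \emph{kernel} with parameters $(p,b)$ is a function $F(x,y)$ on $\C^M\times\C^M$ with the following properties.
\begin{itemize}
\item[(K1)] $\Theta F$ is entire.
\item[(K2)] $F(x_w,y_w)=F(x,y)$ for all $w$, and the translation (\ref{transl}) multiplies $F$ by $e^{b\eta(\gamma)}$.
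\item[(K3)] $F$ is admissible at each hyperplane $x_i=x_j$.
\item[(K4)] $(\partial_{y_m}+p_j)\bigl((y_m-j)F\bigr)$ vanishes on $y_m=j$, for $j=1,\dots,N$.
\end{itemize}
For example, if $G\in W_q$, then $\Sym G=\sum_wG(x_w,y_w)$ is a kernel with $p=0$ and $b=0$. The parameter $b$ will be needed only for Lemma \ref{lem:normal}.

We also allow \emph{formal kernels}. These are series $F=\sum_{d\geq0}F_d(y,s)$ in $s=x-y$, where $F_d$ is a homogeneous polynomial of degree $d$ in $s$ with coefficients meromorphic in $y$. By re-expanding, one may equally take the coefficients to be functions of $x$. Condition (K1) now means that the coefficients of $\Theta F$ are entire. Then $\Theta F$ has a formal Taylor series in $(x,y)$ at each point of the diagonal $x=y$, and this gives (K3) and (K4) their meaning. A kernel is identified with its expansion in $s$.

Let $V(p)$ be the space of formal kernels with parameters $(p,0)$. By Lemma \ref{lem:adm} and Hartogs' theorem, the operators $D_r$, acting in $x$, preserve $V(p)$. For the same reason, if $p=0$, the operators $L_2^{(m)},L_3^{(m)}$, acting in $y_m$, preserve all the conditions except symmetry.

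We rewrite the local conditions in the variables $(y,s)$. Let $\rho_j$ and $c_j$ be the residue and the constant term of $F$ at $y_1=j$, with $s$ fixed. Differentiation in $y_1$ at fixed $x$ is $\partial_{y_1}-\partial_{s_1}$. So (K4) becomes
\begin{equation}\label{R1}
\partial_{s_1}\rho_j=c_j+p_j\rho_j .
\end{equation}
Near $y_1=y_2$, put $\xi=y_1-y_2$, $v=s_1-s_2$ and $U(\xi,v)=(\xi+v)F$. Here $y_1+y_2$, $s_1+s_2$ and the other variables are parameters. Condition (K3) says that $(\partial_vU)(-v,v)=0$, and symmetry gives $U(0,0)=0$. Therefore
\begin{equation}\label{R2}
U(-v,v)=-\int_0^v(\partial_\xi U)(-v',v')\,dv'.
\end{equation}
In degree zero this shows that $F_0(y)$ has no pole on $y_1=y_2$. Thus $F_0$ has only simple poles, located at $y_m\in\tL$. We define
\[
(\iota F)(n)=\Res_{y_1=n_1}\cdots\Res_{y_M=n_M}F_0(y),\qquad n\in\{1,\dots,N\}^M.
\]
If the $n_m$ are distinct, this equals $r_n(n)$, where
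\[
r_n(x)=\Res_{y_1=n_1}\cdots\Res_{y_M=n_M}F(x,y).
\]

\begin{prop}\label{prop:iota}
Let $F$ be a formal kernel.

(i) $\iota F$ vanishes when two arguments coincide. If $b=0$, then $\iota F\in\cS$.

(ii) If $F\in V(0)$, then $H\iota F=\iota KF$, where $K=\sum_mL_2^{(m)}-H_{CM}$.
\end{prop}
\begin{proof}
(i) Fix generic values $x_m=y_m$ for $m\geq3$. Expand $(x_1-x_2)(y_1-j)(y_2-j)F$ at $x_1=x_2=y_1=y_2=j$. This series is antisymmetric, so it begins with $A(x_1-x_2)+A'(y_1-y_2)$. Condition (K3) gives $A=0$, and (K4) gives $A'=0$. Hence $(y_1-j)(y_2-j)F_0$ vanishes at $y_1=y_2=j$. If $b=0$, then $F_0$ is elliptic in $y_1$, and its residues sum to zero.

(ii) We use summation by residues, as in \cite{I95}. Let the $n_m$ be distinct, and set
\begin{equation}\label{fy}
f(y_1)=\Res_{y_2=n_2}\cdots\Res_{y_M=n_M}F_0(y).
\end{equation}
By (i), $f$ is regular at $n_2,\dots,n_M$. Put $t=y_1-n_1$. The same residues of $F(x,y)$ have the form $r_n(x)t^{-1}+k_1(x)t+O(t^2)$. So the coefficient of $t$ in $f$ is $(\frac12\partial_{x_1}^2r_n+k_1)(n)$. The residue theorem for $\wp(y_1-n_1)f(y_1)$ gives
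\[
-\sum_{j\notin\{n_1,\dots,n_M\}}\wp(n_1-j)\,(\iota F)(j,n_2,\dots,n_M)=\bigl(\tfrac12\partial_{x_1}^2r_n+k_1\bigr)(n).
\]
Define $k_m$ in the same way for each index. Then (\ref{Hn}) yields
\[
(H\iota F)(n)=\sum_m(C_0r_n+k_m)(n)-(H_{CM}r_n)(n).
\]
Finally, $C_0r_n+k_m$ is the iterated residue of $L_2^{(m)}F$ at $y=n$.
\end{proof}

Since $\Phi(y,q)$ has residue $\mu(1,q)^j$ at $y=j$, the vector (\ref{GBV}) is exactly $\iota\Sym G$.

\subsection{A kernel is determined by its residues}

In this subsection $b=0$. The termwise residue of $F$ at $y_1=y_2$ is the value of $U$ at $y_1=y_2-v$. By (\ref{R2}) it equals $-I_2$, where $I_2$ is the integral in (\ref{R2}) with the parameter $y_1+y_2$ replaced by $2y_2-v$. Define $I_m$ in the same way for the pair $(1,m)$.

The coefficients of $F$ are elliptic in $y_1$, so $\sum_j\rho_j=\sum_{m\geq2}I_m$. With (\ref{R1}) we obtain
\begin{equation}\label{R3}
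\sum_{j=1}^N(c_j+p_j\rho_j)=\sum_{m=2}^M\partial_{s_1}I_m .
\end{equation}
Note that the parts of degree $d$ of (\ref{R2}) and (\ref{R3}) involve only $F_0,\dots,F_d$.

For a polynomial $g(s)$ and $m\geq2$, set
\[
T_mg=\partial_{s_1}\int_{s_m}^{s_1}g\big|_{(s_1,s_m)\to(t,\,s_1+s_m-t)}\,dt .
\]

\begin{lemma}\label{lem:T}
Let $g$ be a non-zero symmetric polynomial in $s_1,\dots,s_l$ with $\sum_{m=2}^lT_mg=cg$. Then $c\in\{0,1,\dots,l-1\}$.
\end{lemma}
\begin{proof}
Write $g=\sum_\nu g_\nu s^\nu/\nu!$. The integral of $e^{k_1t+k_m(s_1+s_m-t)}$ from $s_m$ to $s_1$ is
\[
\frac{e^{k_1s_1+k_ms_m}-e^{k_ms_1+k_1s_m}}{k_1-k_m}.
\]
Hence $(T_mg)_\nu$ is obtained from the polynomial
\[
\frac{k_1^{\nu_1+1}k_m^{\nu_m}-k_m^{\nu_1+1}k_1^{\nu_m}}{k_1-k_m}\prod_{i\neq1,m}k_i^{\nu_i}
\]
by replacing each monomial $k^{\nu'}$ with $g_{\nu'}$.

Among the $\nu$ with $g_\nu\neq0$, choose one that minimizes $\sum_i\nu_i^2$. By symmetry we may assume that $\nu_1$ is its smallest entry. If $\nu_m=\nu_1$, then $(T_mg)_\nu=g_\nu$. If $\nu_m>\nu_1$, every monomial that occurs has $\nu_1<\nu_1'<\nu_m$ and $\nu_1'+\nu_m'=\nu_1+\nu_m$. Such a $\nu'$ has a smaller sum of squares, so $(T_mg)_\nu=0$. Thus $c$ is the number of $m\geq2$ with $\nu_m=\nu_1$.
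\end{proof}

\begin{prop}\label{prop:inj}
Let $p\in\C^N$ and $d\geq0$. Suppose that $F=F_0+\dots+F_d$ satisfies \textup{(K1)}, \textup{(K2)}, (\ref{R2}) and (\ref{R3}) up to degree $d$, and (\ref{R1}) up to degree $d-1$. If $\iota F=0$, then $F=0$. In particular $\iota:V(p)\to\cS$ is injective.
\end{prop}
\begin{proof}
Suppose $F\neq0$, and let $G$ be its lowest non-zero component. By (K1) the poles of $G$ are simple. By (\ref{R2}) there is no pole on $y_i=y_j$. By (\ref{R1}) the residues at $y_m=j$ do not depend on $s_m$.

Consider the elliptic functions for $\Lambda$ with at most simple poles at $1,\dots,N$, and let $\cR$ be a complement to the constants in this space. We have shown that $G$ is a symmetric element of $(\cR\oplus\C[s])^{\otimes M}$, where the $m$-th factor carries the variables $(y_m,s_m)$.

The function $G|_{y_1=y_2}$ is even in $v$. Hence the lowest part of (\ref{R3}) reads
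\begin{equation}\label{R3low}
\sum_{j=1}^N\bigl(c_j(G)+p_j\rho_j(G)\bigr)=\sum_{m=2}^MT_m\bigl(G|_{y_1=y_m}\bigr).
\end{equation}

Let $r$ be the largest number of factors $\cR$ in a non-zero component of $G$. The residues vanish on $\C[s]$ and separate the elements of $\cR$. If $r=M$, then $G=F_0$ and $\iota F\neq0$. Therefore $l=M-r\geq1$. We can take residues in $y_{l+1},\dots,y_M$ at suitable sites so that the result $g$ is non-zero. By the maximality of $r$, $g$ is a symmetric polynomial in $s_1,\dots,s_l$ which does not depend on $y$.

Take the same residues in (\ref{R3low}). The left side gives $Ng$, and a term with $m\leq l$ gives $T_mg$. For $m>l$, first take the $r-1$ residues in the variables other than $y_m$. At most one factor $\cR$ remains in each component. After setting $y_1=y_m$, it contributes to the last residue only if it stands in position $m$ or in position $1$. So this term gives
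\[
T_m\bigl(g(s_1,s_2,\dots,s_l)+g(s_m,s_2,\dots,s_l)\bigr)=2g .
\]
We conclude that $(N-2r)g=\sum_{m=2}^lT_mg$. Lemma \ref{lem:T} gives $N\leq2r+l-1\leq2M-2$, which contradicts $M\leq N/2$.
\end{proof}

\section{Gaudin limit}\label{sec:lim}

In this section we construct kernels for large $p$, and then continue them to $p=0$.

\subsection{Bloch functions with large momenta}

\begin{prop}\label{prop:bloch}
Let $u^0\in\C^M$ have distinct entries. For $(u,\epsilon)$ near $(u^0,0)$ there are holomorphic functions $g_m(u,\epsilon)$ and a function $\varphi(x;u,\epsilon)$ with the following properties.

(i) $\varphi\prod_{i<j}\sigma(x_i-x_j)$ is holomorphic in all variables, and
\[
\varphi(x+\gamma\e_m)=e^{\epsilon g_m\eta(\gamma)}\varphi(x)\qquad(\gamma\in\Lambda).
\]

(ii) $\varphi(x;u,0)=1$ and $g_m(u,0)=-\sum_{k\neq m}2/(u_m-u_k)$.

(iii) For $\epsilon\neq0$, the function $\psi=e^{u\cdot x/\epsilon}\varphi$ lies in some $\cE_\lambda$. The functions $\epsilon^r\lambda_r$ are holomorphic and equal $e_r(u)$ at $\epsilon=0$.
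\end{prop}
\begin{proof}
For $a\in\C^M$, let $\cT_a$ be the space of functions $\varphi$ such that
\[
\varphi\prod_m\sigma(x_m)\prod_{i<j}\sigma(x_i-x_j)\ \text{ is entire},\qquad\varphi(x+\gamma\e_m)=e^{a_m\eta(\gamma)}\varphi(x).
\]
These are the sections of an ample line bundle on $(\C/\Lambda)^M$ twisted by a flat one. Their dimension is constant, so the $\cT_a$ form a holomorphic vector bundle over $\C^M$.

Write $\varphi=R_{ij}/(x_i-x_j)+C_{ij}+\cdots$ at $x_i=x_j$. Consider the linear conditions
\begin{equation}\label{lin}
\varphi\text{ has no pole on }x_m=0,\qquad(u_i-u_j)R_{ij}+2\epsilon C_{ij}=0,
\end{equation}
for all $m$ and all $i\neq j$. For $\epsilon\neq0$ they say that $e^{u\cdot x/\epsilon}\varphi\in\cQ$. For $\epsilon=0$ and distinct $u_i$ they say that $\varphi$ is entire. In that case a non-zero solution exists only if $a\in\Lambda^M$, and for $a=0$ it is constant.

Choose $\dim\cT_a-1$ scalar equations from (\ref{lin}) which are independent at $(a,u,\epsilon)=(0,u^0,0)$, and normalize $\varphi$ to be $1$ at a fixed generic point. This defines $\varphi$ holomorphically near $(0,u^0,0)$, with $\varphi=1$ for $a=0$, $\epsilon=0$. Let $\Gamma$ be the analytic set where $\varphi$ satisfies all of (\ref{lin}). Near our point, the solution space of (\ref{lin}) is $\C\varphi$ on $\Gamma$ and is zero elsewhere.

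Integrate $\varphi$ in $x_m$ around a period parallelogram, with the other variables fixed and generic. By quasi-periodicity the integral is $2\pi\sqrt{-1}\,a_mh_m$ with $h_m$ holomorphic. By Legendre's relation, $h_m=1$ for $a=0$, $\epsilon=0$. On $\Gamma$ the residue theorem gives
\begin{equation}\label{graph}
a_m=-\frac{\epsilon}{h_m}\sum_{k\neq m}\frac{2C_{mk}}{u_m-u_k}\qquad(m=1,\dots,M).
\end{equation}
By the implicit function theorem, (\ref{graph}) defines a graph $\Gamma'=\{a=\epsilon g(u,\epsilon)\}$, with $g(u,0)$ as in (ii). We have $\Gamma\subset\Gamma'$.

We claim that for $u$ near $u^0$, the point $(0,u,0)$ is a limit of points of $\Gamma$ with $\epsilon\neq0$. Take a sequence $\epsilon\to0$ and Bloch functions $\psi\in\cE_\lambda$ with $\lambda_r=e_r(u/\epsilon)$. By Lemma \ref{lem:adm} and (\ref{char}), we can write $\psi=e^{k\cdot x}\phi$ with $\phi\in\cT_a$, where each $a_m$ lies in the period parallelogram centred at $0$. Put $\varrho=\max(|k|,1/|\epsilon|)$. After rescaling $\phi$ and passing to a subsequence, we may assume that
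\[
a\to a^*,\qquad\phi\to\phi^*\neq0,\qquad k/\varrho\to k^*,\qquad1/(\epsilon\varrho)\to c,
\]
where $\max(|k^*|,|c|)=1$. Dividing $D_r\psi=\lambda_r\psi$ by $\varrho^re^{k\cdot x}$, we obtain $e_r(k^*)=e_r(cu)$ for all $r$. Hence $c\neq0$, and $\epsilon k$ tends to a permutation of $u$. By permuting the variables of $\psi$, we may assume that $\epsilon k\to u$. Then $\phi^*$ solves (\ref{lin}) at $(a^*,u,0)$, so $a^*=0$. The points $(a,\epsilon k,\epsilon)$ prove the claim.

Suppose that a non-zero holomorphic function on $\Gamma'$ vanishes on $\Gamma$. Write it as $\epsilon^lh(u,\epsilon)$ with $h(u,0)\not\equiv0$. The claim gives $h(u,0)\equiv0$, a contradiction. Hence $\Gamma=\Gamma'$, and (i) and (ii) follow.

For $\epsilon\neq0$, the elements of $\cQ$ with the multipliers of $\psi$ form a line, and the $D_r$ preserve this line. Evaluating $\epsilon^rD_r\psi/\psi$ at a generic point gives (iii).
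\end{proof}

\subsection{Solutions near the Gaudin limit}

Let $z\in\C^N$. The Bethe Ansatz equation of the Gaudin model with twist $\beta$ is
\begin{equation}\label{Gaudin}
\sum_{j=1}^N\frac1{u_m-z_j}-\sum_{k\neq m}\frac2{u_m-u_k}=\beta\qquad(m=1,\dots,M).
\end{equation}
Its Bethe vector is $\Omega(u)(n)=\sum_w\prod_m(u_m-z_{n_{w(m)}})^{-1}$, for $n$ with distinct entries.

\begin{prop}[\cite{RV,SV}]\label{prop:RV}
For generic $z$ and $\beta=0$, equation (\ref{Gaudin}) has solutions $u^\alpha$ $(\alpha=1,\dots,\dim\cS)$ with non-zero Jacobian such that the vectors $\Omega(u^\alpha)$ form a basis of $\cS$.
\end{prop}

We fix such a $z$, and we also require the sums of $M$ different entries of $z$ to be pairwise distinct. Let $u^\alpha(\beta)$ be the continuation of $u^\alpha$ to small $\beta$.

For the factors depending on $y$ we make Hermite's Ansatz
\[
\chi(y;\kappa,\epsilon)=e^{-\kappa y/\epsilon}\prod_{j=1}^N\frac{\sigma(y-j-\epsilon t_j)}{\sigma(y-j)},\qquad\kappa\notin\{z_1,\dots,z_N\}.
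\]
This function satisfies (K4) with $p=z/\epsilon$ provided that, for all $j$,
\[
\epsilon\zeta(\epsilon t_j)-\epsilon\sum_{i\neq j}\bigl(\zeta(j-i-\epsilon t_i)-\zeta(j-i)\bigr)=z_j-\kappa .
\]
These equations are holomorphic at $\epsilon=0$, where they read $1/t_j=z_j-\kappa$. So they have a holomorphic solution $t_j(\kappa,\epsilon)$ for small $\epsilon$. The residue of $e^{\kappa y/\epsilon}\chi$ at $y=j$ is then $\epsilon/(\kappa-z_j)+O(\epsilon^2)$.

Take $\psi$ from Proposition \ref{prop:bloch} with $u^0=u^\alpha$, and set
\[
F^\alpha=\Sym\Bigl(\psi(x)\prod_{m=1}^M\chi(y_m;u_m,\epsilon)\Bigr).
\]
This satisfies (K1), (K3) and (K4). By (\ref{sigma}) it satisfies (K2) with $b=\epsilon\beta$ if
\[
g_m(u,\epsilon)-\sum_{j=1}^Nt_j(u_m,\epsilon)=\beta\qquad(m=1,\dots,M).
\]
At $\epsilon=0$ this system is exactly (\ref{Gaudin}). The implicit function theorem solves it for $u$, and we arrive at the following statement.

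\begin{prop}\label{prop:large}
For small $\epsilon\neq0$ and small $\beta$, there are kernels $F^\alpha(\epsilon,\beta)$ with parameters $(z/\epsilon,\epsilon\beta)$ such that $D_rF^\alpha=\lambda^\alpha_rF^\alpha$. The functions $\epsilon^{-M}\iota F^\alpha$ and $\epsilon\lambda_1^\alpha$ are holomorphic near $(\epsilon,\beta)=(0,0)$. At $\epsilon=0$ they equal $\Omega(u^\alpha(\beta))$ and $\sum_mu_m^\alpha(\beta)$.
\end{prop}

\subsection{Continuation to momentum zero}

\begin{thm}\label{thm:iso}
For every $h\in\C$, the map $\iota:V(hz)\to\cS$ is bijective. For fixed $\Psi\in\cS$, each component $F_d$ of its preimage is a polynomial in $h$.
\end{thm}
\begin{proof}
Injectivity is Proposition \ref{prop:inj}. For large $h$, surjectivity follows from Proposition \ref{prop:large} with $\epsilon=1/h$ and $\beta=0$, together with Proposition \ref{prop:RV}. Let $F(h)$ be the preimage of $\Psi$ for large $h$.

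Fix $d$. The sums $F_0+\dots+F_d$ which satisfy (K1), (K2) and (\ref{R2}) up to degree $d$ have elliptic coefficients with poles of bounded order. So they form a finite-dimensional space, and it does not depend on $h$. On this space impose (\ref{R1}) and (\ref{R3}), truncated as in Proposition \ref{prop:inj}, and the equation $\iota F=\Psi$.

This is a linear system with coefficients polynomial in $h$. Its homogeneous part is injective for every $h$, and it is solvable for large $h$. Hence its solution is rational in $h$. At a pole, the leading Laurent coefficient would be a non-zero solution of the homogeneous system. So the solution is a polynomial.

Thus $F(h)$ extends to all $h$. Conditions (K3) and (K4) consist of identities which are polynomial in $h$ and hold for large $h$. Therefore they hold for every $h$.
\end{proof}

\section{Eigenstates for the Inozemtsev chain}\label{sec:eig}
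\subsection{Completeness}

We now know that $V(0)\cong\cS$. It remains to factorize the formal kernels in $V(0)$.

\begin{prop}\label{prop:fact}
Every element of $V(0)$ is a finite sum of elements of the spaces $W_q$. The spaces $W_q$ for different ordered $q$ are linearly independent.
\end{prop}
\begin{proof}
By (\ref{Lame}), the operators $L_2,L_3$ generate a copy of the coordinate ring of the smooth affine curve $(\C/\tL)\setminus\{0\}$. Let $\mathfrak m$ be the maximal ideal of a point $q_1$, and consider formal power series in $y$ at a point outside $\tL$.

Eliminating higher derivatives from (\ref{Lame}) gives a first order equation with leading coefficient $\twp(q_1)-\twp(y)$. So the series annihilated by $\mathfrak m$ form a line. As the local ring is a discrete valuation ring, those annihilated by $\mathfrak m^l$ form a space of dimension at most $l$. The functions $\partial_q^i\Phi(y,q_1)$ with $i<l$ belong to this space. They are independent, because the $i$-th power of a uniformizer sends $\partial_q^i\Phi$ to a non-zero multiple of $\Phi$. Hence they form a basis.

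Let $\cA$ be the ring generated by all $L_2^{(m)},L_3^{(m)}$. The space $W_q$ consists of generalized eigenvectors of $\cA$ for the point $q$. This proves the second assertion.

The ring $\cA$ is a finite module over its symmetric part, and the symmetric part preserves $V(0)$. So $\cA V(0)$ is finite-dimensional and splits into generalized eigenspaces of $\cA$. Let $G$ lie in the one for $q$. For generic fixed $x$, it is a power series in $y-x$. By the above it has the form (\ref{Wq}), and by Cramer's rule the $\psi_\nu$ are meromorphic. It is invariant under (\ref{transl}).

We must check that $\psi_\nu\in\cQ$. Write $\Theta G=\sum_\nu\hat\psi_\nu(x)f_\nu(y)$ with $\hat\psi_\nu=\psi_\nu\prod_{i<j}\sigma(x_i-x_j)$. The $f_\nu$ are finitely many linearly independent entire functions. So at any point $x^0$, some square matrix of their partial derivatives is invertible. Near $x^0$, each $\hat\psi_\nu$ is therefore a combination, with holomorphic coefficients, of the functions $\partial_y^\kappa(\Theta G)|_{y=x}$. These are entire by (K1), so $\hat\psi_\nu$ is entire.

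The same argument applies to $(\partial_{x_i}-\partial_{x_j})((x_i-x_j-\gamma)G)$ near a generic point of $x_i-x_j=\gamma$. With (K3) and periodicity, it shows that $\psi_\nu$ is admissible there.
\end{proof}

\begin{thm}\label{thm:complete}
Let $1\leq M\leq N/2$, and let $\tau$ be any point of the upper half plane.

(i) $\cS=\bigoplus_qB_q$, where $q$ runs over unordered $M$-tuples. Each $B_q$ is invariant under $H$. In particular
\[
\sum_q\dim B_q=\binom NM-\binom N{M-1}.
\]

(ii) Every eigenvalue of $H$ on $B_q$ is the energy (\ref{BE}) of a solution $(q,\psi)$ to the Bethe Ansatz equation.

(iii) If $(q,\psi)$ is a solution with distinct roots, then the Bethe vector (\ref{BV}) is a non-zero eigenvector of $H$ in $\cS$, with eigenvalue (\ref{BE}).
\end{thm}
\begin{proof}
By Proposition \ref{prop:fact}, $V(0)$ is the direct sum of the spaces $\Sym W_q$ over unordered $q$. The operator $K$ preserves $W_q$ and commutes with $\Sym$. Since $B_q=\iota\Sym W_q$, part (i) follows from Theorem \ref{thm:iso} and Proposition \ref{prop:iota}.

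An eigenvector of $H$ in $B_q$ corresponds to an eigenvector of $K$ in $\Sym W_q$. Its component $G\in W_q$ is non-zero by symmetry, and has the same eigenvalue. Take $\nu$ of maximal total degree with $\psi_\nu\neq0$. A suitable element of $\cA$ sends $G$ to $\psi_\nu(x)\prod_m\Phi(y_m,q_m)$. This function lies in $W_q$ and again has the same eigenvalue for $K$. By (\ref{Lame}), $(q,\psi_\nu)$ is a solution with that energy, which proves (ii).

In the situation of (iii), the $M!$ terms of $\Sym(\psi\prod_m\Phi(y_m,q_m))$ lie in different spaces $W_{q'}$. Hence this kernel is non-zero, and so is its image under $\iota$. The eigenvalue is given by (\ref{Lame}).
\end{proof}

\subsection{The Hermitian chain}

In this subsection $\tau$ is purely imaginary. We show that the derivatives in (\ref{GBV}) are absent when the roots are distinct. The idea of excluding multiplicities by means of a Hermitian form is taken from \cite{MTV}. We need three lemmas.

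\begin{lemma}\label{lem:normal}
The operators $D_r$ are diagonalizable on $V(0)$.
\end{lemma}
\begin{proof}
Set $\langle\Psi,\Psi'\rangle=\sum_n\Psi(n)\Psi'(n)$. Let $F$ and $\check F$ be kernels with parameters $(p,b)$ and $(-p,-b)$, and form $f$ and $\check f$ as in (\ref{fy}). The product $f\check f$ is elliptic, and it is regular at $n_2,\dots,n_M$. At any other site $n_1$, (K4) gives
\[
f=\frac{r_n(n)}{y_1-n_1}+(\partial_{x_1}r_n-p_{n_1}r_n)(n)+\cdots .
\]
So the residue of $f\check f$ there is $\partial_{x_1}(r_n\check r_n)(n)$. Summing over $n$ and using symmetry, we obtain
\begin{equation}\label{skew}
\langle\iota D_1F,\iota\check F\rangle+\langle\iota F,\iota D_1\check F\rangle=0 .
\end{equation}

Next we separate the eigenvalues of $D_1$. Let $Z$ be multiplication by $\sum_mz_{n_m}$, and let $\Omega_m$ be the Gaudin vector with $u_m$ omitted. For a solution of (\ref{Gaudin}), the $sl_2$ commutation relations give
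\[
\Bigl(\sum_mu_m-Z\Bigr)\Omega(u)=S^-\sum_m\Omega_m,\qquad S^+\Omega(u)=\beta\sum_m\Omega_m .
\]
Hence $\Omega(u)$ is an eigenvector of $Z+\beta^{-1}S^-S^+$ with eigenvalue $\sum_mu_m$. By our choice of $z$, the operator $Z$ has simple spectrum on the vectors with $M$ reversed spins. So does $Z+\beta^{-1}S^-S^+$, for all but finitely many $\beta$. The vectors $\Omega(u^\alpha(\beta))$ are independent, so the sums $\sum_mu_m^\alpha(\beta)$ are distinct for small $\beta\neq0$.

Apply (\ref{skew}) to $F^\alpha(\epsilon,\beta)$ and $F^{\alpha'}(-\epsilon,\beta)$ with $\alpha\neq\alpha'$. We have just shown that $\lambda_1^\alpha(\epsilon,\beta)+\lambda_1^{\alpha'}(-\epsilon,\beta)$ is not identically zero. Therefore
\[
\langle\iota F^\alpha(\epsilon,\beta),\iota F^{\alpha'}(-\epsilon,\beta)\rangle=0
\]
identically, and in particular at $\beta=0$.

Let $A_r(h)$ be the operator on $\cS$ which corresponds to $D_r$ on $V(hz)$. It is a polynomial in $h$ by Theorem \ref{thm:iso}. For large $h$, the orthogonality shows that $A_r(h)$ and the transpose $A_r(-h)^T$ are both diagonal in the basis $\iota F^\alpha(1/h,0)$. So they commute for all $h$, including $h=0$.

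Since $\tau$ is purely imaginary, the map $F\mapsto\overline{F(\bar x,\bar y)}$ preserves $V(0)$, commutes with $D_r$, and conjugates $\iota F$. Thus $A_r(0)$ is real and commutes with its transpose. It is normal, and hence diagonalizable.
\end{proof}

\begin{lemma}\label{lem:scalar}
For all $\lambda\in\C^M$ and $\gamma\in\Lambda$, the operator $\psi(x)\mapsto\sum_m\psi(x+\gamma\e_m)$ is a scalar on $\cE_\lambda$.
\end{lemma}
\begin{proof}
Take $\psi$ from Proposition \ref{prop:bloch} with a fixed small $\epsilon\neq0$. By (\ref{char}), its multipliers in the $M$ variables are distinct characters of $\Lambda$. So the functions $\psi(x_w)$ are independent and form a basis of $\cE_\lambda$. The operator has the same eigenvalue on all of them. As $u$ varies, these $\lambda$ fill an open set. The monodromy is holomorphic in $\lambda$ by Proposition \ref{prop:CEO}, so the statement holds for all $\lambda$.
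\end{proof}

\begin{lemma}\label{lem:node}
A character of $\Lambda$ equals $\mu(\cdot,q)$ for at most two points $q\in\C/\tL$. If there are two such points, then $\twp$ takes different values at them.
\end{lemma}
\begin{proof}
The function $Y(q)=\tilde\zeta(q)-\tilde\eta(\tau)q/\tau$ has period $\tau$. Suppose that $q\not\equiv q'$ give the same character. By Legendre's relation, we can add an integer to $q'$ so that the exponents defining $\mu(\tau,q)$ and $\mu(\tau,q')$ are equal. This means $Y(q)=Y(q')$. The equality $\mu(N,q)=\mu(N,q')$ then gives $\delta=q'-q\in(\tau/N)\Z$, and $\delta\notin\tau\Z$.

The derivative $Y'=-\twp-\tilde\eta(\tau)/\tau$ is real on the circle $C=(\frac12+\tau\R)/\tau\Z$. So the real part of $Y$ is constant on $C$. The elliptic function $Y(\cdot+\delta)-Y$ has order two. On $C$ it is purely imaginary with mean zero, so both of its zeros lie on $C$. Hence, after a common integer shift, $q$ and $q'$ lie on $C$.

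For the same reason $Y'$ has exactly two zeros on $C$, and they are simple. Thus $Y$ takes each value at most twice on $C$. If it takes a value twice, then $Y'$ has opposite signs at the two points.
\end{proof}

\begin{thm}\label{thm:herm}
Let $\tau$ be purely imaginary. If the roots $q_m$ are distinct, then $B_q$ is spanned by Bethe vectors (\ref{BV}). Hence $\cS$ has a basis of eigenvectors of $H$, each of which is either a Bethe vector (\ref{BV}) or a generalized Bethe vector (\ref{GBV}) with a repeated root.
\end{thm}
\begin{proof}
For distinct roots, $\Sym$ embeds $W_q$ into $V(0)$. By Lemma \ref{lem:normal}, $W_q$ is spanned by joint eigenvectors $G$ of the $D_r$. The coefficients $\psi_\nu$ of such a $G$ lie in one space $\cE_\lambda$. By Lemma \ref{lem:scalar} and invariance under (\ref{transl}), $G$ is an eigenvector of $G\mapsto\sum_mG(x,y+\gamma\e_m)$ for each $\gamma\in\Lambda$.

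Holomorphic germs $f$ at $q$ act on sums of the form (\ref{Wq}) by
\[
f\cdot\partial_q^\nu\prod_m\Phi(y_m,q_m)=\partial_q^\nu\Bigl(f\prod_m\Phi(y_m,q_m)\Bigr).
\]
The operator above is the action of $f_\gamma(q')=\sum_m\mu(\gamma,q'_m)$. The maximal ideal acts nilpotently on each such sum, so $G$ is annihilated by all the germs $f_\gamma-f_\gamma(q)$.

We show that these germs generate the maximal ideal. It suffices to show that their differentials span the cotangent space. Suppose that they all vanish on a tangent vector $(c_m)$, that is,
\[
\sum_mc_m\,\mu(\gamma,q_m)\bigl(\tilde\eta(\gamma)+\gamma\twp(q_m)\bigr)=0\qquad(\gamma\in\Lambda).
\]
Exponential polynomials on $\Lambda$ with different characters are linearly independent, and so are the functions $\tilde\eta(\gamma)$ and $\gamma$. Hence $\sum c_m=\sum c_m\twp(q_m)=0$, where the sums run over any one class of indices with the same character. Lemma \ref{lem:node} forces all $c_m$ to vanish.

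So $G$ is annihilated by the maximal ideal, which means $G=\psi(x)\prod_m\Phi(y_m,q_m)$ with $\psi\in\cE_\lambda$. This proves the first assertion. The second follows from Theorem \ref{thm:complete}, because $H$ is diagonalizable on each $B_q$.
\end{proof}

\section{Comments}\label{sec:com}
\subsection{}
We have stated the Ansatz with an arbitrary Bloch eigenfunction $\psi$, as in \cite{I95}. The formula of \cite{FV} parametrizes such functions by auxiliary variables. We have not used it, and we do not claim that those variables are non-degenerate at every solution of (\ref{BAE}).

\subsection{}
Our results hold for every period, but they do not say at which periods repeated roots occur. It would be interesting to know whether all roots are distinct for generic $\tau$.

\subsection{}
By Theorem \ref{thm:iso}, the operators $D_r$ and the symmetric elements of $\cA$ act on $\cS$ and commute with $H$. It is natural to ask how they are related to the Hamiltonians of \cite{Ch}.

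\appendix
\section{}
The following formulae are standard; see \cite{WW}. For $\gamma\in\Lambda$, the quasi-period $\eta(\gamma)=\zeta(x+\gamma)-\zeta(x)$ is additive in $\gamma$, and
\begin{equation}\label{sigma}
\frac{\sigma(x+\gamma-t)}{\sigma(x+\gamma)}=e^{-\eta(\gamma)t}\,\frac{\sigma(x-t)}{\sigma(x)} .
\end{equation}
Legendre's relations for the two lattices are
\[
\eta(N)\tau-\eta(\tau)N=\tilde\eta(1)\tau-\tilde\eta(\tau)=2\pi\sqrt{-1}.
\]
Consequently every character of $\Lambda$ has the form
\begin{equation}\label{char}
\gamma\mapsto\exp\bigl(k\gamma+a\eta(\gamma)\bigr),\qquad(k,a)\in\C^2 .
\end{equation}
Two pairs give the same character exactly when they differ by $(-\eta(\gamma'),\gamma')$ for some $\gamma'\in\Lambda$. At the origin we have
\[
\wp(x)=\frac1{x^2}+O(x^2),\qquad\Phi(y,q)=\frac1y-\frac{\twp(q)}2y-\frac{\twp'(q)}6y^2+O(y^3).
\]

\end{document}
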